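\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cptwo}{\mathbb{CP}^2}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\Dh}{\widehat{D}}
\newcommand{\lk}{\overline{\kappa}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The symplectic isotopy problem for rational unicuspidal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every symplectic rational curve in the complex projective plane whose only singularity is a cusp is symplectically isotopic to a complex curve, and that the topological type of the cusp determines the isotopy class. The degree and the number of Puiseux pairs are arbitrary. The proof also completes the classification of complex rational unicuspidal plane curves: those whose complement is of log general type are Orevkov's curves. The main tools are Donaldson's diagonalization theorem, Heegaard Floer homology, and pseudoholomorphic rulings.
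\end{abstract}

\maketitle

\section{Introduction}

A plane curve is rational cuspidal if it has geometric genus zero and all its singularities are cusps, that is, locally irreducible. Classifying these curves is an old problem in algebraic geometry. Golla and Starkston~\cite{GS} introduced their symplectic counterparts, whose singularities are modeled on complex ones, and left the following question open.

\begin{question}\label{q:main}
Is every symplectic rational cuspidal curve in $\cptwo$ symplectically isotopic to a complex curve?
\end{question}

They gave a positive answer, with uniqueness of the isotopy class, for unicuspidal curves with one Puiseux pair and for curves of degree at most $5$. Golla and K\"utle~\cite{GK} reached degree $7$. An example of Orevkov~\cite[Section~8]{GS} shows that the answer becomes negative if reducible singularities are allowed.

These proofs start from a list of the possible singularities. For a cusp with arbitrarily many Puiseux pairs no such list was known, even for complex curves. Our main result answers Question~\ref{q:main} for all curves with one cusp.

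\begin{theorem}\label{t:main}
Every symplectic rational unicuspidal curve in $\cptwo$ is symplectically isotopic to a complex curve. Two such curves are symplectically isotopic whenever their cusps are topologically equivalent.
\end{theorem}

In particular, rational unicuspidal curves form no Zariski pairs.

The argument also has a consequence in algebraic geometry. Complex rational unicuspidal curves $C$ are sorted by the log Kodaira dimension $\lk$ of $\cptwo\setminus C$. The value $0$ does not occur~\cite{Ts}, and the cases $\lk=-\infty$ and $\lk=1$ were classified by Kashiwara~\cite{Ka} and Tono~\cite{To1}. Orevkov~\cite{Or} constructed two sequences $C_{4k}$, $C^*_{4k}$ with $\lk=2$. Tono~\cite{To2} proved that a curve with $\lk=2$ is projectively equivalent to one of these if its proper transform $\Ct$ in the normal crossing resolution has $\Ct^2=-2$. Other singularity types had been excluded for one or two Puiseux pairs~\cite{FLMN,Liu,Bo}, in degree at most $30$~\cite{DS}, and under the negativity conjecture~\cite{PP}. We need none of these assumptions.

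\begin{theorem}\label{t:complex}
A complex rational unicuspidal plane curve with $\lk=2$ is projectively equivalent to one of Orevkov's curves. Hence the lists of Kashiwara, Tono, and Orevkov contain all complex rational unicuspidal plane curves.
\end{theorem}

We do not settle Question~\ref{q:main} for curves with several cusps. The following partial result comes out of the same constructions.

\begin{theorem}\label{t:two}
Let $C\subset\cptwo$ be a symplectic rational curve whose singularities are two cusps, and suppose that $\Ct^2\ge-1$. Then $C$ is symplectically isotopic to a complex curve, and to every symplectic rational curve with the same singularities.
\end{theorem}

The proofs are organized by the integer $s=-\Ct^2$. When $s\le2$, the resolution of a unicuspidal curve carries a ruling that meets the total transform at most three times, and the birational techniques of~\cite{GS} apply. Rulings of this kind are a classical tool for open algebraic surfaces. Symplectically, Li and Ning~\cite{LN} used them to show that a connected divisor whose adjoint class has negative area deforms to a K\"ahler pair.

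The main difficulty is the case $s\ge3$. Here we cap off the complement of the curve with a positive definite plumbing in which one sphere is made singular. This singular point absorbs all Puiseux pairs but the last. Donaldson's theorem then gives a lattice embedding. The plumbing, and this use of it, are known for torus knots~\cite{OwS,AGLL}; iterated torus knots are studied by lattice embeddings in~\cite{Lo}. The general embedding problem is long. Ours is short because of two further constraints. The first is a characteristic vector of almost minimal norm, in the spirit of~\cite{SSW}. The second is the Ozsv\'ath--Szab\'o $\tau$-inequality for the singular sphere. Only two possibilities survive for the last Puiseux pair, and each produces a ruling.

\subsubsection*{Organization}
Section~\ref{s:curves} fixes notation and recalls the topological obstructions that we use. Section~\ref{s:rulings} turns suitable rulings into isotopies. Section~\ref{s:lattice} contains the lattice argument. The three theorems are proved in Section~\ref{s:isotopy}.

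\section{Unicuspidal curves}\label{s:curves}

Singular symplectic curves, equisingular isotopies, and symplectic proper transforms are as defined in~\cite[Sections~2.2 and~3.1]{GS}. As in that paper, complex curves count as singular symplectic curves.

\subsection{Resolution of the cusp}\label{ss:res}

The facts in this subsection can be found in~\cite{Wall,EN}.

We write $[a_1,\dots,a_k]$ for a weighted chain, $[p/q]$ for the chain given by the negative continued fraction of $p/q$, and $2^{[k]}$ for a string of $k$ twos. In a configuration of curves, the weight of a curve is minus its self-intersection. A weighted forest $\Delta$ defines a lattice, in which each vertex has square equal to its weight and adjacent vertices pair to $-1$. Its determinant is $\det\Delta$, with $\det\emptyset=1$. If $\Delta$ is a positive definite tree, the basis dual to the vertices satisfies
\begin{equation}\label{e:path}
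v^\vee\cdot v'^\vee=\frac{\det(\Delta\setminus[v,v'])}{\det\Delta},
\end{equation}
where $[v,v']$ is the path from $v$ to $v'$, endpoints included.

Let $C\subset\cptwo$ be a symplectic rational unicuspidal curve of degree $d$. The link $K$ of its cusp is the $(n,\beta)$-cable of an algebraic knot $K'$, possibly trivial, where $2\le n<\beta$ are coprime. The semigroups and Milnor numbers of $K$ and $K'$ are related by
\begin{equation}\label{e:cable}
\Gamma=\bigsqcup_{i=0}^{n-1}(i\beta+n\Gamma'),\qquad \mu=n\mu'+(n-1)(\beta-1).
\end{equation}
The number $\mu'$ is even, and $\Gamma'$ has $\mu'/2$ gaps, all smaller than $\mu'$. Let $0<\beta^*<n$ and $0<n^*<\beta$ be the inverses of $\beta$ modulo $n$ and of $n$ modulo $\beta$.

Let $X$ be the normal crossing resolution and $D\subset X$ the reduced total transform of $C$. The last exceptional curve $E$ has weight $1$, and the other exceptional curves have weight at least $2$. Removing $E$ from $D$ leaves three connected pieces:
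\begin{itemize}
\item the proper transform $\Ct$, of weight $s=n\beta-d^2$;
\item a chain $T=[n/(n-\beta^*)]$, listed starting from $E$;
\item a tree $B$ of determinant $\beta$.
\end{itemize}
The adjunction formula $\mu=(d-1)(d-2)$ becomes
\begin{equation}\label{e:adj}
3d=n+\beta+1-s-n\mu'.
\end{equation}

Let $R$ be the component of $B$ that meets $E$. Put $V=B-R$ and $b=\det V$. Since $B+E+T$ is unimodular,
\begin{equation}\label{e:b}
nb=\beta\beta^*-1.
\end{equation}
The graph $V$ is connected, with one exception. The exception occurs when $K'$ is itself the $(n',\beta')$-cable of an algebraic knot $K''$, with $2\le n'<\beta'$, and $\beta=nn'\beta'+1$. Then $R$ is a branching vertex, and $V$ has two components, of determinants $n'$ and $\beta'$, both adjacent to $R$.

\subsection{Topological obstructions}

A regular neighborhood of $C$ has boundary $S^3_{d^2}(K)$, and its complement $W$ is a rational homology ball. We use four results.

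\begin{enumerate}[label=(O\arabic*)]
\item\label{o:BL} \emph{The semigroup condition}~\cite[Theorem~6.5]{BL}; see~\cite[Section~2.4]{GS} for symplectic curves. For $0\le j\le d-2$, the set $\Gamma\cap[0,jd]$ has $\binom{j+2}{2}$ elements.
\item\label{o:Don} \emph{Donaldson's theorem}~\cite{Do}. The intersection lattice of a closed, smooth, positive definite $4$-manifold $M$ is the standard lattice $\Z^N$.
\item\label{o:tau} \emph{The $\tau$-inequality.} Suppose also that $b_1(M)=0$, and that $M$ contains the trace of an integral surgery on an algebraic knot with Milnor number $\mu'$. If $x\in\Z^N$ is the class of the $2$-handle, then
\[
x^2-\|x\|_1\ge\mu',\qquad\text{where }\|x\|_1=\textstyle\sum|x_i|.
\]
This is~\cite[Theorem~1.1]{OSz}, applied to the core of the handle in $-(M\setminus B^4)$, together with the equality $2\tau=\mu'$ for algebraic knots~\cite{Liv}.
\item\label{o:Le} \emph{L\^e's theorem}~\cite{Le}. Concordant algebraic knots are isotopic.
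\end{enumerate}

\section{Rulings and birational transformations}\label{s:rulings}

In this section $C$ is a symplectic rational cuspidal curve in $\cptwo$ with any number of cusps. The pair $(X,D)$ is its normal crossing resolution, possibly blown up further at double points of $D$. Thus $D$ is a tree of $b_2(X)$ spheres.

\subsection{Rulings}

Suppose that a subtree of $D$ can be blown down to a single sphere of square $0$. Let $F_\infty$ be the total transform of that sphere, with multiplicities, and $F$ its homology class. Choose a tame almost complex structure $J$ for which $D$ is holomorphic. Then $F$ is $J$-nef, and the following facts are standard.

\begin{enumerate}[label=(R\arabic*)]
\item\label{r:fibers} Each point of $X$ lies on a unique $J$-curve in the class $F$, called a fiber. All but finitely many fibers are embedded spheres. The others are trees of embedded spheres, and each can be blown down onto any given component of multiplicity one.
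\item\label{r:count} Blowing down the reducible fibers yields an $S^2$-bundle over $S^2$. So the components of fibers span $F^\perp$, and $b_2(X)=2+\sum(k_i-1)$, where $k_i$ is the number of components of the $i$th reducible fiber.
\item\label{r:generic} If $J$ is generic away from $D$, every component of a reducible fiber that is not in $D$ is a $(-1)$-sphere.
\end{enumerate}
The existence of the curves comes from~\cite{Mc}, and their tree structure for arbitrary tame $J$ is~\cite[Theorem~1.5]{LZ}. The rest follows from positivity of intersections, adjunction, and the index formula. For integrable $J$, \ref{r:fibers} and~\ref{r:count} are classical.

A component $Y$ of $D$ lies in a fiber if $Y\cdot F=0$. Otherwise we call it \emph{horizontal}; it is a \emph{section} if $Y\cdot F=1$, and a \emph{bisection} if $Y\cdot F=2$.

Take $J$ generic, and let $\Dh$ be the union of $D$ with the reducible fibers. After a small perturbation of the new components, $\Dh$ has only positive transverse double points.

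\begin{lemma}\label{l:graph}
The weighted dual graph of $\Dh$ depends only on the singularities of $C$, on the extra blow-ups, and on the choice of $F_\infty$ in the graph of $D$.
\end{lemma}

\begin{proof}
Let $X_1$ and $X_2$ come from two curves with the same data. Identify $H_2(X_1)$ with $H_2(X_2)$ using the classes of the line and of the exceptional spheres. This matches the classes of the components of $D$. It also matches the classes represented by symplectic $(-1)$-spheres, since this set is invariant under deformation~\cite{Mc}. Two distinct classes in this set pair non-negatively.

Let $A$ be the class of a component of $\Dh_2$ outside $D_2$, and suppose that it is not the class of a component of $\Dh_1$. By~\ref{r:generic}, $A$ pairs non-negatively with every component of every fiber of $X_1$. Since $A\cdot F=0$, all these pairings vanish. By~\ref{r:count}, $A$ is orthogonal to $F^\perp$, which contains $A$. This contradicts $A^2=-1$. By symmetry, $\Dh_1$ and $\Dh_2$ have the same component classes, and so the same graph.
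\end{proof}

\subsection{Plane models}

Call a configuration in $\cptwo$ \emph{standard} if its symplectic realizations form a single isotopy class, which contains a complex curve. Two configurations are birationally equivalent if a reduced total transform of one blows down to the other by contracting some of its components. We need three results of Golla and Starkston.

\begin{enumerate}[label=(B\arabic*)]
\item\label{b:equiv} A configuration birationally equivalent to a standard one is standard~\cite[Corollary~3.19]{GS}.
\item\label{b:line} Uniqueness of the isotopy class is preserved by adding a transverse line through at most two singular points, or a line tangent to a conic component and otherwise generic~\cite[Proposition~5.1]{GS}. A line and a conic each have a unique isotopy class.
\item\label{b:cusp} The union of a rational curve of degree $r+1$ with an $(r,r+1)$-cusp and a line meeting it with order $r+1$ at a smooth point is standard~\cite[Proposition~5.12]{GS}.
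\end{enumerate}

\begin{prop}\label{p:models}
Suppose that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item\label{m:a} The horizontal components of $D$ are at most three pairwise disjoint sections.
\item\label{m:b} They are a section $G$ and a bisection disjoint from $G$.
\item\label{m:c} Blowing down inside the fibers takes $\Dh$ to the following configuration in an $S^2$-bundle: a section $G$ of square $-k<0$, two fibers, and a rational curve $\overline R$ with $\overline R\cdot G=1$ and $\overline R\cdot F=r\ge2$. The curve $\overline R$ meets the first fiber only at a smooth point, which lies on $G$. Its only singularity is an $(r,kr+1)$-cusp on the second fiber.
\end{enumerate}
Then $C$ is symplectically isotopic to a complex curve, and to every symplectic rational curve with the same singularities.
\end{prop}

\begin{proof}
Undoing the resolution takes $\Dh$ to a plane configuration containing $C$. By Lemma~\ref{l:graph}, every curve with the singularities of $C$ extends, up to isotopy, to a realization of this same configuration. So it suffices to show that the configuration is standard. By~\ref{b:equiv} we may first modify $\Dh$ by blow-ups and blow-downs prescribed by its graph.

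Blow down the reducible fibers to reach an $S^2$-bundle. Recall that an elementary transformation blows up a point and contracts the proper transform of the fiber through it. Those used below are all centered on fibers belonging to the configuration.

In case~\ref{m:a}, elementary transformations at the intersection points of the sections make them pairwise disjoint again. If there are three, they then have square $0$, and one more transformation on $F_\infty$ gives one of them square $-1$. With fewer sections, transformations on $F_\infty$ achieve the same while keeping them disjoint. Contract the section of square $-1$. We obtain lines through a common point in $\cptwo$, and at most two other lines. Starting with the latter, we can build this configuration using~\ref{b:line}.

In case~\ref{m:b}, perform elementary transformations at the points where the bisection meets $G$ until the two are disjoint. Then perform them at the double points of the bisection until it is smooth. If now $G^2=-e$, the bisection has class $2(G+eF)$ and genus $e-1$, so $e=1$. Contracting $G$ gives a conic and some lines through a point off the conic. By Riemann--Hurwitz, at most two of the lines are tangent to the conic. Adding these first, we can again use~\ref{b:line}.

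In case~\ref{m:c}, an elementary transformation at the cusp lowers $k$ by one, so we may assume $k=1$. Contracting $G$ gives the configuration in~\ref{b:cusp}, together with the line through its two singular points. This line is added by~\ref{b:line}.

In each case the complex realizations, with labeled components and singular points, form a non-empty connected family. So the plane model is standard.
\end{proof}

\section{A definite four-manifold}\label{s:lattice}

We return to a unicuspidal curve, with the notation of Section~\ref{ss:res}. Throughout this section we assume $s\ge3$. Our goal is the following.

\begin{theorem}\label{t:lattice}
If $s\ge3$, there are $\eps\in\{1,2\}$ and an integer $\alpha\ge1$ such that
\[
T=[2^{[s-1]},\eps^2+1],\qquad \beta^*=\eps^2,\qquad n=\eps^2s+1,\qquad \eps d=\alpha n^2+1,\qquad b=\alpha^2n^2+2\alpha.
\]
\end{theorem}

\subsection{The plumbing}

Let $\Delta$ be the star-shaped tree with central vertex $c$ of weight $2$ and with legs
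\[
S=[2^{[s-1]}],\qquad Q=[n/\beta^*],\qquad [\beta/n^*],
\]
each listed starting from $c$. Read backwards, the third leg is $[\beta/n]$. It therefore consists of a chain $P=[n/(n-\beta^*)]$, with the same weights as $T$, followed by a vertex $v_*$ of weight $\lceil\beta/n\rceil\ge2$. Let $u$ be the last vertex of $P$, and let $N$ be the number of vertices of $\Delta$. The lattice $\Lambda$ of $\Delta$ is positive definite, of determinant $d^2$, because
\[
2-\frac{s-1}{s}-\frac{\beta^*}{n}-\frac{n^*}{\beta}=\frac1s-\frac1{n\beta}=\frac{d^2}{sn\beta}.
\]

Take the usual framed link of unknots for the plumbing on $\Delta$, and tie $K'$ into the component $v_*$. Let $Z$ be the resulting $2$-handlebody. Then $\partial Z=S^3_{d^2}(K)$. Indeed, when $K'$ is trivial this is the Seifert presentation of surgery on the torus knot $T(n,\beta)$; see~\cite{OwS,AGLL}. The singular fiber of order $\beta$ is a meridian of the component $v_*$. Tying in $K'$ replaces a neighborhood of this fiber by the exterior of $K'$, sending its meridian to the longitude of $K'$ and the regular fiber to the slope $\beta/n$. This is the operation that turns $T(n,\beta)$ into the cable $K$.

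The manifold $M=Z\cup W$ is closed and positive definite, with $b_1=0$ and $b_2=N$. By~\ref{o:Don}, $\Lambda$ is a sublattice of index $d$ in $\Z^N$. Moreover, $\Lambda^*/\Lambda\cong H_1(\partial Z)\cong\Z/d^2$. Put $x=-v_*$. Then $x\cdot u=1$, and $x$ is orthogonal to all vertices other than $u$ and $v_*$.

\subsection{A characteristic vector}

Define $w\in\Lambda^*$ by
\begin{equation}\label{e:w}
w\cdot v=v^2-2\quad(v\ne u,v_*),\qquad w\cdot u=u^2,\qquad w\cdot x=x^2+2-\mu'.
\end{equation}

\begin{lemma}\label{l:w}
There is an orthonormal basis $e_0,\dots,e_{N-1}$ of $\Z^N$ in which $w=3e_0+e_1+\dots+e_{N-1}$.
\end{lemma}

\begin{proof}
Let $\Lambda_0$ be the lattice of $\Delta\setminus v_*$, which has determinant $n^2$. Write $w=w'+w''$ and $x=x'+x''$, with $w',x'\in\Lambda_0\otimes\Q$ and with $w'',x''$ orthogonal to $\Lambda_0$. Taking duals in $\Lambda_0$, we have $x'=u^\vee$ and $(x'')^2=d^2/n^2$.

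We first compute $(w')^2$ using an auxiliary embedding of $\Lambda_0$. The legs $P$ and $Q$ are complementary. So the chain formed by $P$, a vertex of weight $1$, and $Q$ arises from $[1,1]$ by blowing up edges. Embed $[1,1]$ as $(g_1,-g_1)$, where the $g_i$ are orthonormal and $g_1$ is the end that will become $u$. At each blow-up, add a new $g_i$ to the two ends of the edge and take $-g_i$ as the new vertex. Finally, with $s$ further unit vectors $g'_i$, add $g'_1$ to the central vertex, and let $S$ be $(g'_2-g'_1,\dots,g'_s-g'_{s-1})$. This embeds $\Lambda_0$ in $\Z^{N-1}$ with finite index. The vector $(1,\dots,1)$ satisfies the first two conditions in~\eqref{e:w} at every stage. Hence it equals $w'$, and $(w')^2=N-1$.

Next let $t$ and $\sigma$ be the last vertices of $Q$ and $S$. The sum of all vertices of $\Lambda_0$ pairs with a vertex $v$ to give $v^2$ minus the valency of $v$. Therefore
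\[
w'=\sum v+c^\vee-t^\vee-\sigma^\vee+u^\vee,
\qquad
w'\cdot u^\vee=1+\frac{ns-s-n}{n^2}+(u^\vee)^2,
\]
where the second equality uses~\eqref{e:path}. With $d^2=n\beta-s$ and~\eqref{e:adj}, we obtain
\[
w''\cdot x''=x^2+2-\mu'-w'\cdot u^\vee=\frac{n+\beta+1-s-n\mu'}{n}=\frac{3d}{n}.
\]
As $w''$ and $x''$ are proportional, $(w'')^2=9$. So $w^2=N+8$.

It remains to see that $w$ is a characteristic vector of $\Z^N$; its entries are then odd, and the lemma follows. Let $\chi\in\Z^N$ be characteristic. Since $\mu'$ is even, $w$ is characteristic for $\Lambda$, so $w=\chi+2y$ with $y\in\Lambda^*$. From $w^2\equiv\chi^2\pmod 8$ we get $y^2+\chi\cdot y\in\Z$. Let $k$ be the order of $y$ modulo $\Z^N$. The discriminant form on the cyclic group $\Lambda^*/\Lambda$ is non-degenerate, so $y^2$ has denominator exactly $k^2$. But $k\,\chi\cdot y\in\Z$. Thus $k=1$.
\end{proof}

Write $v_i=v\cdot e_i$. Combining~\ref{o:tau} with~\eqref{e:w} gives $w\cdot x\ge\|x\|_1+2$. Equivalently,
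\begin{equation}\label{e:key}
(w-\kappa)\cdot x\ge2\qquad\text{for every }\kappa\in[-1,1]^N.
\end{equation}

The other conditions in~\eqref{e:w} restrict the remaining vertices. For $v\in\Z^N$ put
\[
\psi(v)=v^2-w\cdot v=v_0(v_0-3)+\sum_{i\ge1}v_i(v_i-1),
\]
and call an entry $v_i$ \emph{bad} if $i\ge1$ and $v_i\notin\{0,1\}$. We have $\psi(u)=0$, and $\psi(v)=2$ for the other vertices $v\ne v_*$. If $\psi(v)\le2$, then $0\le v_0\le3$ and $v$ has at most two bad entries. It can have two only if $\psi(v)=2$ and $v_0\in\{1,2\}$.

\subsection{The lattice embeddings}

One of the complementary legs $P$, $Q$ starts with a $2$. Call it $L_1$, and call the other $L_2$. Say that $L_1$ starts with exactly $m-1\ge1$ twos, and let $q$ be the first vertex of $L_2$. There are two possibilities:
\begin{itemize}
\item $L_1=[2^{[m-1]}]$ and $L_2=[m]$; or
\item the twos of $L_1$ are followed by a vertex $p$ with $p^2\ge3$, the leg $L_2$ has at least two vertices, and $q^2=m+1$.
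\end{itemize}
The leg $S$, the vertex $c$, and the initial twos of $L_1$ form a chain of at least four twos. Such a chain embeds in only one way. There are orthonormal vectors $y_1,\dots,y_s,z_1,\dots,z_m\in\Z^N$ with
\[
S=(y_1-y_2,\dots,y_{s-1}-y_s),\qquad c=z_1-y_1,\qquad L_1=(z_2-z_1,\dots,z_m-z_{m-1},\dots).
\]
If $v$ is orthogonal to $S$, then $v\cdot y_i$ does not depend on $i$, and we denote it by $\alpha(v)$.

\begin{lemma}\label{l:q}
The vectors $y_i$ and $z_j$ are among $e_1,\dots,e_{N-1}$, except that $z_m=e_0$ if $u=z_m-z_{m-1}$. Moreover $\alpha(q)=1$, and $\alpha(v)=0$ for every other vertex $v$ of $P\cup Q$.
\end{lemma}

\begin{proof}
The vector $w$ is orthogonal to $S$ and has only one entry equal to $3$. So $\alpha(w)=\pm1$, and the vectors $\alpha(w)y_i$ are among $e_1,\dots,e_{N-1}$. A vertex $v$ of $P\cup Q$ has at most two bad entries, and $s\ge3$, so $\alpha(w)\alpha(v)\in\{0,1\}$.

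For $v\in P\cup Q$, let $f_v>0$ be the determinant of the part of $P$ or $Q$ beyond $v$. Put
\[
\Phi=nc+\sum_{v\in P\cup Q}f_vv,\qquad \phi=\sum_{v\in P\cup Q}f_v\alpha(v).
\]
Then $\Phi$ is orthogonal to $P$ and $Q$, and $\Phi\cdot c=n$. So $\Phi^2=n^2$. Also $\Phi\cdot y_1=\phi-n$, which forces $\phi\ge0$. If $\phi=0$, then $\Phi=-ny_1$, contradicting $\Phi\cdot x=f_u=1$. Hence $\phi>0$ and $\alpha(w)=1$. The first assertion now follows from~\eqref{e:w}.

Let $\Sigma$ be the sum of the vertices of the chain $P\cup\{c\}\cup Q$. Then $\psi(\Sigma)=0$, so $\Sigma$ has at most one bad entry. Its entries along $y_2$ and $y_3$ both equal $\sum_{v\in P\cup Q}\alpha(v)$. So exactly one vertex of $P\cup Q$ has $\alpha(v)=1$.

Suppose that this vertex is not $q$. It is not one of the initial twos of $L_1$ either, so $p$ exists and $q^2=m+1$. From $\alpha(q)=0$ and $q\cdot c=-1$ we get $q\cdot z_j=-1$ for all $j$. Counting bad entries gives $m=2$ and $q=e_0-z_1-z_2$. Let $r$ be the second vertex of $L_2$. Then
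\[
-1=r\cdot q=r_0-2\alpha(r),\qquad 0=p\cdot q=p_0-2\alpha(p)+1.
\]
Since $r_0,p_0\ge0$, we get $\alpha(r)=\alpha(p)=1$, a contradiction.
\end{proof}

Let $\overline L_2$ be the chain $L_2$ with $q$ replaced by $\bar q=q-\sum y_i$. Let $\overline L_1$ be the chain $L_1$ with its initial twos deleted and with $p$ replaced by $\bar p=p+z_m$; it is empty if $p$ does not exist. By Lemma~\ref{l:q}, these chains are orthogonal to each other and to all the $y_i$ and $z_j$. Together they have $N-s-m$ vertices.

Put $h=\det(L_2\setminus q)$, which is coprime to $n$. The determinants of the successive tails of $L_1$ are $n,n-h,\dots,n-mh$, down to the tail beyond $p$. Hence
\[
\det\overline L_1=h,\qquad a:=\det\overline L_2=n-sh.
\]
As a Gram determinant, $a$ is non-negative. If $a=0$, then $h=1$ and $q=\sum y_i$. Then $\psi(q)=0$, so $q=u$ and $1=x\cdot q=s\alpha(x)$, which is absurd. Thus $a\ge1$.

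The primitive closures of $\overline L_1$ and $\overline L_2$ are therefore orthogonal complements in $\Z^{N-s-m}$. They have the same determinant, which divides $\gcd(a,h)=1$. So each is spanned by a subset of the $e_i$, and $a$ and $h$ are perfect squares. Let $U$ be the primitive closure of $\overline L_2$.

\begin{lemma}\label{l:a}
We have $\alpha(x)\ge1$, $u\in L_1$, and $a=1$.
\end{lemma}

\begin{proof}
Let $\xi,\theta\in U\otimes\Q$ be dual to the first and last vertices of $\overline L_2$. By~\eqref{e:path}, $\xi\cdot\theta=1/a$. We claim that $\theta^2\le1$ and that the entries of $\xi$ lie in $[-1,1]$. If all weights are at least $2$, then~\eqref{e:path} gives $\xi^2,\theta^2<1$. Otherwise $\bar q=\pm e_i$, and the claim is clear if there is no other vertex. If there is one, deleting the $i$th coordinate blows down $\bar q$, removes an entry $\pm1$ from $\xi$, and leaves $\theta$ unchanged. The claim follows by induction. All weights in $\overline L_1$ are at least $2$, so the duals of its end vertices have norm less than $1$.

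Write $\alpha=\alpha(x)$. Put $\iota=1$ if $u\in L_2$, and $\iota=0$ otherwise. The pairings of $x$ with the vertices determine its components:
\begin{itemize}
\item $x\cdot y_i=x\cdot z_j=\alpha$, except that $x\cdot z_m=\alpha+1$ if $z_m=e_0$;
\item the component of $x$ in $U$ is $-s\alpha\xi+\iota\theta$;
\item its component along $\overline L_1$ is $\alpha\bar p^{\,\vee}$, plus the dual of the last vertex if $\iota=0$.
\end{itemize}
In particular $x_0\le s|\alpha|+1$, and $x_0\le|\alpha|+1-\iota$ if $e_0\notin U$.

If $\alpha=0$, then $x^2\le1$, whereas $x^2=\lceil\beta/n\rceil\ge2$. If $\alpha<0$, then $x$ has at least $s+1$ entries equal to $\alpha$, so
\[
w\cdot x-\|x\|_1\le2(s|\alpha|+1)-2(s+1)|\alpha|\le0.
\]
This contradicts~\eqref{e:key}. So $\alpha\ge1$.

Now apply~\eqref{e:key} with $\kappa$ equal to $-\xi$ on $U$ and to $1$ in all other coordinates. Since $\psi(\bar q)=\psi(q)$, the component of $w$ in $U$ is $\sum_{v\in\overline L_2}v-\xi+(2\iota-1)\theta$. Outside $U$, the vector $w-\kappa$ is $2e_0$ or $0$. We obtain
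\[
2\le-s\alpha\Big(1+\frac{2\iota-1}{a}\Big)+\iota(1+\theta^2)+2(\alpha+1-\iota).
\]
As $\theta^2\le1$, this implies $s\big(1+(2\iota-1)/a\big)\le2$. Since $s\ge3$, we must have $\iota=0$ and $a\le3$. Finally, $a$ is a square, so $a=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lattice}]
By Lemma~\ref{l:a}, $L_1=P$ and $L_2=Q$. So $h=\beta^*$ and $n=sh+1$. It follows that $Q=[s+1,2^{[h-1]}]$ and $P=[2^{[s-1]},h+1]$.

If $h>1$, then $p=u$ is the only vertex contributing to $\overline L_1$, so $\bar p$ is a multiple of some $e_i$. We have $\psi(\bar p)=\psi(p)-\psi(-z_m)=-2$. This forces $\bar p=2e_0$ and $h=4$. Thus $h=\eps^2$ with $\eps\in\{1,2\}$.

Let $\alpha=\alpha(x)$. In both cases $x$ has $2s$ entries equal to $\alpha$, and $x_0=(\alpha+1)/\eps$. What remains is its component in $U$, whose square is $s^2\alpha^2\xi^2=s^2\alpha^2h$. Hence
\[
hx^2=2sh\alpha^2+(\alpha+1)^2+s^2h^2\alpha^2=\alpha^2n^2+2\alpha+1.
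\]
From $h\beta\equiv1\equiv-hs\pmod n$ and $x^2=\lceil\beta/n\rceil$ we get $\beta=nx^2-s$. Therefore
\[
hd^2=h(n\beta-s)=n^2hx^2-(n^2-1)=(\alpha n^2+1)^2,
\]
and~\eqref{e:b} gives $b=hx^2-1=\alpha^2n^2+2\alpha$.
\end{proof}

\section{Isotopy classification}\label{s:isotopy}

\subsection{The case $s\le2$}

\begin{prop}\label{p:small}
Let $C$ be a symplectic rational cuspidal curve in $\cptwo$.
\begin{enumerate}
\item If $C$ has $k\le2$ cusps and $\Ct^2\ge-1$, there is a ruling as in Proposition~\ref{p:models}\ref{m:a}, with at most $k+1$ horizontal sections.
\item If $C$ has one cusp and $\Ct^2=-2$, there is a ruling as in Proposition~\ref{p:models}\ref{m:b}.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), choose a cusp. Blow up repeatedly at the point of $\Ct$ lying over it, until $\Ct^2=-1$. The exceptional curve $E^+$ meeting $\Ct$ at that point is a $(-1)$-sphere with at most two other neighbors. Take $F_\infty=\Ct+E^+$. The horizontal components are the neighbors of this chain. They are sections, and they are disjoint because $D$ is a tree.

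For (2), let $E^-$ be the penultimate exceptional curve. It has weight $2$, it meets $E$, and it has at most one other neighbor. Take $F_\infty=\Ct+2E+E^-$. The third neighbor of $E$ is a bisection, and the other neighbor of $E^-$ is a section disjoint from it, provided that this neighbor exists. If it did not, then $T=[2]$, because $\det B=\beta\ge3$. So $n=2$ and $d^2=2\beta-2$. Writing $d=2j$, we would get $\mu'=j^2-3j+1$ from~\eqref{e:adj}. This is odd, which is impossible.
\end{proof}

\subsection{The case $s\ge3$}\label{ss:large}

Let $C$ be unicuspidal with $s\ge3$, and let $\eps$ and $\alpha$ be as in Theorem~\ref{t:lattice}. Write $T=(T_1,\dots,T_{s-1},G)$, and take
\[
F_\infty=\Ct+sE+(s-1)T_1+\dots+T_{s-1}.
\]
Then $G$ is a section, $R\cdot F=s$, and $V$ lies in fibers. In this subsection $J$ need not be generic.

The tree $D$ has $b_2(X)$ components, of which $s+3$ are not in $V$. For each reducible fiber other than $F_\infty$, let $\sigma_i$ be the number of its components outside $D$. By~\ref{r:count}, $\sum(\sigma_i-1)=1$. Each such fiber meets $G$ in a component of multiplicity one, which is not in $D$. The fiber can be blown down onto this component, so it contains another component of square $-1$. The latter is not in $D$ either, since the weights in $V$ are at least $2$. So each $\sigma_i$ is at least $2$.

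It follows that there is exactly one reducible fiber besides $F_\infty$. Its support is $A_0+A+V$, where $A_0$ is the component meeting $G$. When we blow it down onto $A_0$, each connected component of $V+A$ must contain a $(-1)$-sphere. Hence $V+A$ is connected and blows down to a point.

\begin{lemma}\label{l:RA}
We have $R\cdot A=0$. If $V$ is disconnected, then $\beta'\le d$.
\end{lemma}

\begin{proof}
The section $G$, the components of $F_\infty$, and the components of $V+A$ form a basis of $H_2(X)$. This basis consists of $A$ and the components of $D-R$. So the coefficient of $A$ in the class of $R$ is, up to sign, the order of $H_2(X)$ modulo the span of $D$. That quotient is $H_2(\cptwo)/[C]=\Z/d$.

The components of $V+A$ span a unimodular lattice, orthogonal to the rest of the basis. Computing the coefficient with~\eqref{e:path} gives
\[
d=\sum_{Y\subset V+A}(R\cdot Y)\,\det\big((V+A)\setminus[Y,A]\big).
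\]
All terms are non-negative. The term $Y=A$ is $(R\cdot A)\,b$, and $b>d$ by Theorem~\ref{t:lattice}. So $R\cdot A=0$.

If $V$ is disconnected, take $Y$ to be the neighbor of $R$ in the component of determinant $n'$. The path $[Y,A]$ misses the other component, so this term is a positive multiple of $\beta'$.
\end{proof}

\begin{lemma}\label{l:conn}
The graph $V$ is connected.
\end{lemma}

\begin{proof}
Suppose not. Then $\beta=nn'\beta'+1$, so $\eps=1$ and $n=s+1\ge4$. Put $\lambda=\alpha n$. Theorem~\ref{t:lattice} and~\eqref{e:adj} give
\[
d=n\lambda+1,\qquad b=n'\beta'=\lambda^2+2\alpha=\alpha(d+1),\qquad \beta=nb+1,\qquad \mu'=b-3\lambda.
\]
Since $\beta'\le d$, we have $n'>\alpha$. Since $\beta'>n'$, we have $\beta'>\lambda$.

Let $\rho(y)=\#(\Gamma'\cap[0,y])$. By~\eqref{e:cable}, the condition~\ref{o:BL} reads
\begin{equation}\label{e:count}
\sum_{i=0}^{n-1}\rho\Big(j\lambda-ib+\frac{j-i}{n}\Big)=\binom{j+2}{2}\qquad(0\le j\le d-2).
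\end{equation}
For integers $y\ge\mu'$ we have $\rho(y)=y+1-\mu'/2$.

Taking $j=1$ gives $\rho(\lambda)=3$. For $j=2\lambda+1$, the first three terms of~\eqref{e:count} are
\[
\rho(2\lambda^2+\lambda+2\alpha),\qquad\rho(\lambda^2+\lambda),\qquad\rho(\lambda-2\alpha-1).
\]
The first two add up to $2\lambda^2+5\lambda+2=\binom{j+2}{2}-1$, so the third is at most $1$. Thus the two smallest positive elements of $\Gamma'$ satisfy
\[
\lambda-2\alpha\le\gamma_1<\gamma_2\le\lambda.
\]

Both are smaller than $\beta'$, so they lie in $n'\Gamma''$, where $\Gamma''$ is the semigroup of $K''$. Their difference is at most $2\alpha<2n'$. So it equals $n'$, and $n'\le2\alpha$. Hence the two smallest positive elements of $\Gamma''$ are consecutive integers $r-1$ and $r$, with $r\ge2$. Being coprime, they generate the semigroup of the branch, and $K''$ has Milnor number $(r-1)(r-2)$. Put $k=\lambda-rn'\ge0$. Note that $r<n$, because $n'>\alpha$.

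Now take $j=r$ in~\eqref{e:count}. Only the term $i=0$ is non-zero, and it equals $\rho(r\lambda)$. Moreover $\beta'>\lambda^2/n'\ge r\lambda$. So
\[
\binom{r+2}{2}=\#\Big(\Gamma''\cap\Big[0,r^2+\frac{rk}{n'}\Big]\Big)=\binom{r+2}{2}-1+\Big\lfloor\frac{rk}{n'}\Big\rfloor,
\]
and therefore $rk\ge n'$. In particular $k>0$.

If $r=2$, then $n'=\gamma_1\ge\lambda-2\alpha\ge\lambda/2$, contradicting $k>0$. So $r\ge3$. The formula~\eqref{e:cable} for the Milnor number of $K'$, together with $\mu'=n'\beta'-3\lambda$, gives $\beta'=n'(r^2+1)+3k+1$. Substituting this into $n'\beta'=\lambda^2+2\alpha$, we find
\[
k^2+2\alpha=n'\big(n'+1-(2r-3)k\big).
\]
Since $(2r-3)k\ge rk\ge n'$, the right-hand side is at most $n'\le2\alpha$. This again contradicts $k>0$.
\end{proof}

Blow down $V+A$ to a point $o\in A_0$, and blow down $F_\infty$ onto $\Ct$. We obtain an $S^2$-bundle $\mathbb F$ in which $G^2=-\eps^2$. The image $\overline R$ of $R$ satisfies $\overline R\cdot F=s$ and $\overline R\cdot G=1$. It meets the fiber $\Ct$ only at the point $\Ct\cap G$, and it is smooth away from $o$.

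\begin{prop}\label{p:large}
The curve $\overline R$ has an $(s,n)$-cusp at $o$. Consequently, Proposition~\ref{p:models}\ref{m:c} applies, with $r=s$ and $k=\eps^2$.
\end{prop}

\begin{proof}
By Lemmas~\ref{l:RA} and~\ref{l:conn}, $R$ meets $V+A$ in a single point. So $\overline R$ has one branch at $o$, and its link is an algebraic knot.

The complement of a regular neighborhood of $G\cup\Ct$ in $\mathbb F$ is a $4$-ball. The knot in which $\overline R$ meets the boundary of this ball is determined by the chain $\Ct+E+T$ and by the fact that $R$ meets it once, on $E$. Since $n=\eps^2s+1$, the same data arise when the affine curve $\{y^s=x^n\}$ is compactified in the Hirzebruch surface $\mathbb F_{\eps^2}$ and resolved at infinity. So this knot is $T(s,n)$.

Removing a small ball around $o$ leaves an annulus in $\overline R$. It is a concordance from the link at $o$ to $T(s,n)$. By~\ref{o:Le}, the two knots are isotopic.
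\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:two}]
Propositions~\ref{p:small} and~\ref{p:large} provide, in every case, a ruling to which Proposition~\ref{p:models} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:complex}]
Let $C$ be a complex rational unicuspidal curve, and take $J$ to be the complex structure of $X$. By Tono's theorem~\cite{To2}, it suffices to prove that $\lk\le1$ whenever $s\ne2$.

If $s\le1$, the ruling of Proposition~\ref{p:small} has $D\cdot F\le2$. Then $(K_X+D)\cdot F\le0$, so $K_X+D$ is not big.

Suppose that $s\ge3$, and use the notation of Section~\ref{ss:large}. Identify $\mathbb F\setminus(G\cup\Ct)$ with $\C^2$, so that the fibers are the vertical lines and $o$ is the origin. The cusp at $o$ has multiplicity $s=\overline R\cdot F$. So the function $x$, which has degree $s$ on $\overline R$, is totally ramified at $o$ as well as at infinity. We can therefore parametrize $\overline R$ by $x=t^s$ and $y=f(t)$, where $f$ is a polynomial. Its degree is $n$, because $\overline R\cdot G=1$. Since the cusp has type $(s,n)$, the lower terms of $f$ form a polynomial in $t^s$. After a change of coordinates, $\overline R=\{y^s=x^n\}$.

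Thus $\cptwo\setminus C$ has a Zariski open subset isomorphic to $\C^2\setminus\{x(y^s-x^n)=0\}$. This subset carries a non-trivial $\C^*$-action, so it is not of log general type. The log Kodaira dimension does not decrease on passing to an open subset, and hence $\lk\le1$.
\end{proof}

\end{document}
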